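\documentclass{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

\title{The Lyapunov exponents of randomly perturbed convex billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there are convex billiard tables, with boundary of class $C^{2+\alpha}$ and everywhere positive curvature, in which almost every orbit has a positive Lyapunov exponent. Every $C^3$ table with positive curvature is a $C^{2+\alpha}$ limit of such tables. They have positive metric entropy, which solves the problem of finding a $C^2$ convex billiard with this property. We also deduce a closing lemma for convex billiards.
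\end{abstract}

\section{Introduction}

We study billiards in convex planar domains whose curvature is continuous and nowhere zero. Let $\T=\R/2\pi\mathbb{Z}$ and call $h\in C^2(\T)$ a \emph{table} if
\[
\rho_h=h+h''>0 .
\]
Such an $h$ is the support function of a strictly convex domain, and $\rho_h(\psi)$ is the radius of curvature at the boundary point whose outer normal has angle $\psi$. If $h$ is of class $C^{2+\alpha}$ then so is the boundary.

The billiard map $T_h$ acts on the set $X_h$ of oriented lines meeting the interior of the domain, and preserves the usual measure $m$ on lines. For almost every $x\in X_h$ the Lyapunov exponent
\[
\lambda_h(x)=\lim_{n\to\infty}\frac1n\log\|DT_h^n(x)\|
\]
exists. We call $h$ \emph{hyperbolic} if $\lambda_h>0$ almost everywhere.

\subsection{Chaos in smooth convex tables}

The classical chaotic convex billiards have corners or jumps in curvature. This leads to a long-standing question:
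\begin{equation}\label{question}
\text{Can a convex billiard with $C^2$ boundary have positive metric entropy?}
\end{equation}
It appears in Gutkin's list of open problems \cite{gutkin}, along with the same question for strictly convex tables with $C^1$ boundary. We answer both in the affirmative, by adding a random function to an arbitrary smooth table.

\subsection{Prevalence and random labels}

A Borel subset of a Banach space is \emph{prevalent} if some compactly supported probability measure gives full mass to each of its translates \cite{hsy}. Fraser and Hyde \cite{fh} proved that the graph of a prevalent continuous function has Hausdorff dimension 2. They attach independent random labels to the construction intervals of a fat Cantor set. The intervals shrink doubly exponentially, while the weights of the labels decay far more slowly. The gaps are used only for interpolation. The resulting random function satisfies a non-concentration estimate which survives the addition of any fixed function, and Fubini's Theorem finishes the proof.

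We use this idea to build the curvature of a table. If $N$ successive collisions fall in different construction intervals, then the orbit meets $N$ independent curvatures, and its derivative behaves like a random matrix product. The labels are large enough for this product to grow, and for the labels of later generations to preserve the growth. The main difficulty, which has no counterpart in \cite{fh}, is that the orbit itself depends on the labels. We must prove that it does not return to an interval which it has already visited.

\subsection{History}

Bunimovich \cite{bunimovich} showed that the stadium is hyperbolic. Further hyperbolic tables with focusing arcs were found by Wojtkowski \cite{wojtkowski}, Markarian \cite{markarian} and Donnay \cite{donnay}, and strictly convex ones with corners by Bunimovich, Zhang and Zhang \cite{bzz}. None of the convex examples is $C^2$, and smoothing a stadium can create stable periodic orbits \cite{bg}. On the other hand, Lazutkin \cite{lazutkin} proved that a sufficiently smooth table with positive curvature has a family of caustics of positive measure. Such a table is never hyperbolic.

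More is known outside the class of billiards. Liang and Yang \cite{ly} showed that non-zero exponents on a set of positive volume are $C^1$ dense among conservative diffeomorphisms. Berger and Turaev \cite{bt} created positive metric entropy by $C^\infty$ small perturbations of any area-preserving map with an elliptic point. These perturbations do not take billiard maps to billiard maps. Positive exponents are also known when fresh noise is added at every step, for the standard map \cite{bxy} and for billiards \cite{ddg}. Very recently, positive metric entropy has been announced for the standard map itself at large parameters \cite{openai, slijepcevic}. To our knowledge, question (\ref{question}) has remained open.

Several classical ideas enter our proof. We use the support function coordinates of Bialy and Mironov \cite{bm}, eigenvalue averaging in the manner of Wegner \cite{wegner}, and fractional moments as in \cite{am}. Growth of random products is obtained by Furstenberg's method of unitary representations \cite{furstenberg}; see \cite{svw, bdq} for quantitative results of this kind. Controlling close returns through random perturbations is central to the work of Kaloshin and Hunt \cite{kh}, and preventing cancellation one scale at a time is central to that of Young \cite{young}.

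\section{Results}

\subsection{Positive Lyapunov exponents}

Write $\|u\|_{2+\alpha}=\|u\|_\infty+\|u'\|_\infty+\|u''\|_\infty+[u'']_\alpha$, where $[\,\cdot\,]_\alpha$ is the H\"older seminorm. Our main theorem is as follows.

\begin{thm}\label{main}
There is an absolute constant $\alpha>0$ with the following property. For every $\varepsilon_0>0$ there is a Borel probability measure $\mu$, supported by a compact set
\[
K\subset\{u\in C^{2+\alpha}(\T)\mid \|u\|_{2+\alpha}\leq\varepsilon_0\},
\]
such that for every $f\in C^3(\T)$ with $\rho_f>\varepsilon_0$, the table $f+u$ is hyperbolic for $\mu$-almost all $u\in K$.
\end{thm}

We give the proof in Sections \ref{separation} and \ref{mainproof}. As in the definition of prevalence, a single measure serves for all $f$. However, we require $f$ to be $C^3$, so we do not claim that hyperbolicity is prevalent in $C^{2+\alpha}(\T)$. By Lazutkin's theorem, $C^{2+\alpha}$ cannot be replaced by $C^r$ for large $r$.

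\subsection{Entropy and periodic orbits}

The H\"older continuity of the curvature makes Pesin theory available, and so we can answer question (\ref{question}).

\begin{cor}\label{entropy}
Every $C^3$ table, and in particular the disc, is a $C^{2+\alpha}$ limit of hyperbolic $C^{2+\alpha}$ tables. Each of these tables has positive metric entropy with respect to the normalised measure $m$, and its hyperbolic periodic points are dense in phase space.
\end{cor}

We also obtain a closing lemma in which only the table is perturbed. Here we identify $X_h$ with $\T\times(0,\pi)$, using the point and the angle of collision.

\begin{cor}\label{closing}
Let $f$ be a $C^\infty$ table and let $U\subset\T\times(0,\pi)$ be open and non-empty. Arbitrarily $C^{2+\alpha}$ close to $f$ there is a $C^\infty$ table with a hyperbolic periodic point in $U$. Consequently, a Baire typical $C^2$ table has a dense set of hyperbolic periodic points.
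\end{cor}

Both corollaries are proved in Section \ref{corproofs}. Our value of $\alpha$ is very small, and we do not prove that the tables are ergodic. The argument leaves the following questions unanswered.

\begin{ques}
What is the supremum of those $r$ for which there is a hyperbolic $C^r$ table? Is there a $C^\infty$ table with positive metric entropy?
\end{ques}

\section{Preliminary results and notation}

In this section we describe the billiard map, construct $\mu$, and collect the estimates needed in Section 4.

\subsection{The billiard map and Jacobi fields}\label{billiard}

Let $(\varphi,p)$ denote the line $\{z\mid z\cdot(\cos\varphi,\sin\varphi)=p\}$, oriented by $(-\sin\varphi,\cos\varphi)$. Then $dm=d\varphi\,dp$. A line $x=(\varphi,p)\in X_h$ leaves the domain at the boundary point with normal angle $\psi=\psi_h(x)$, and makes an angle $\theta\in(0,\pi)$ with the boundary there. We have $\psi=\varphi+\theta$ and
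\begin{equation}\label{map}
p=h(\psi)\cos\theta-h'(\psi)\sin\theta,\qquad
T_h(\varphi,p)=\big(\varphi+2\theta,\ p+2h'(\psi)\sin\theta\big).
\end{equation}
For fixed $\varphi$, the derivative of the first expression with respect to $\theta$ is $-\rho_h(\psi)\sin\theta$. Hence $dm=\rho_h(\psi)\sin\theta\,d\psi\,d\theta$. If $\bar x$ denotes $x$ with the opposite orientation, then $T_h(\overline{T_hx})=\bar x$.

A variation $(d\varphi,dp)$ displaces the point with coordinate $\sigma$ along the line by $y=dp-\sigma\,d\varphi$ in the normal direction. Its slope is $y'=-d\varphi$. At the point of collision, differentiating (\ref{map}) gives
\begin{equation}\label{dpsi}
d\psi=-\frac{y}{\rho_h\sin\theta},\qquad
(y,y')\mapsto-(y,\ y'-\kappa y),\qquad \kappa=\frac{2}{\rho_h\sin\theta}.
\end{equation}
Let $\ell$ be the length of the next chord, so that $\ell\geq2(\min\rho_h)\sin\theta$. Up to sign and a bounded change of frame, $DT_h(x)$ is therefore
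\[
M(x)=F(\ell)L(\kappa),\qquad
F(\ell)=\begin{pmatrix}1&\ell\\0&1\end{pmatrix},\qquad
L(\kappa)=\begin{pmatrix}1&0\\-\kappa&1\end{pmatrix}.
\]

Along an orbit $x_t=T_h^tx$ we write $\psi_t,\theta_t,\rho_t,\kappa_t,\ell_t$ for the corresponding quantities. After removing the signs, the displacements at the collisions satisfy the Jacobi equation
\begin{equation}\label{jacobi}
\frac{y_t-y_{t-1}}{\ell_{t-1}}-\frac{y_{t+1}-y_t}{\ell_t}-\kappa_ty_t=0 .
\end{equation}
The \emph{source at $s$} is the solution $t\mapsto G(s,t)$ which vanishes at $s$ and has slope 1 there. Since Wronskians are constant, $G(s,t)=-G(t,s)$.

Finally, replace $h'$ by $h'+b$ in (\ref{map}), leaving $h$ unchanged, and let $w_h(x)$ be the derivative of the outgoing line with respect to $b$ at $b=0$. One finds $d\theta/db=-1/\rho_h$, and that $w_h(x)$ is the variation with
\begin{equation}\label{tilt}
y=0,\qquad y'=2/\rho_h
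\end{equation}
at the point of collision.

\subsection{The random function, the compact set $K$ and the measure $\mu$}

Let $1/r$ be an integer and let $0<\delta<1/2$. Divide $\T$ into $1/r$ arcs of length $2\pi r$. The \emph{core} of an arc $I$ with centre $\psi_I$ is the set where $|\psi-\psi_I|\leq\pi r(1-\delta)$. Fix a smooth cut-off $\chi_\delta$, supported in $(-\pi,\pi)$ and equal to 1 on $[-\pi(1-\delta),\pi(1-\delta)]$, whose $q$th derivative is $O(\delta^{-q})$ for $q\leq3$.

A \emph{level} with parameters $(r,\delta)$ is a function given on each arc $I$ by
\[
v(\psi)=\chi_\delta(s/r)\big(a_0+a_1s+\tfrac12a_2s^2\big),\qquad s=\psi-\psi_I,
\]
where the \emph{label} $(a_0,a_1,a_2)$ of $I$ satisfies $|a_q|\leq\delta^4r^{2-q}$. Thus $v$ is smooth, it is a polynomial on each core, and
\begin{equation}\label{levelbounds}
\|v^{(q)}\|_\infty=O(\delta^{4-q}r^{2-q}),\qquad 0\leq q\leq3 .
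\end{equation}

Let $A$ be a large integer. It is an absolute constant, chosen so that the estimates in Section 4 hold. Let $N_1$ be a large power of 2, depending on $\varepsilon_0$, and put $N_{k+1}=N_k^{A^7}$. At \emph{stage $k$} we write $N=N_k$ and
\[
D=N^A,\quad \tau=D^{-A},\quad r_1=\tau^A,\quad r_2=r_1^A,\quad r_3=r_2^A,\quad r_4=r_3^A .
\]
Stage $k$ consists of four random levels. Level $j$ has $r=r_j$. The first three have $\delta=N^{-5}$ and the fourth has $\delta=N^{-1/100}$. Coefficients which are not mentioned below are zero.
\begin{itemize}
\item[(1)] Every arc has the same coefficient $a_2=\beta$, where $\beta$ is uniform in $[0,\tau]$.
\item[(2)] The arc $I$ has $a_2=N^{-30}\xi_I$ if $|\xi_I|\leq N^{10}$, and $a_2=0$ otherwise. Here $\xi_I$ is symmetric $\frac12$-stable, with characteristic function $\exp(-|t|^{1/2})$.
\item[(3)] The arc $I$ has $a_1=b_I$, where $b_I$ is uniform in $[-N^{-20}r_3,N^{-20}r_3]$.
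\item[(4)] The label of each arc is uniform in the box $|a_0|\leq\delta^4r_4^2$, $|a_1|\leq\delta^4r_4$, $|a_2|\leq\delta^5$.
\end{itemize}
All these choices, at all stages, are independent. Let $(\Omega,\mathbb{P})$ be the resulting probability space, let $u_\omega$ be the sum of all the levels, and let $\mu$ be the law of $u_\omega$. The points lying in a core at every level form a fat Cantor set, as in \cite{fh}.

\begin{lma}\label{compact}
Let $\alpha=1/(200A^6)$. If $N_1$ is large enough, then the $C^{2+\alpha}$ norms of the levels always sum to at most $\varepsilon_0$, and $\mu$ is supported by a compact set $K$ as in Theorem \ref{main}.
\end{lma}

\begin{proof}
By (\ref{levelbounds}) and interpolation, a level of stage $k$ has norm $O(\delta r^{-\alpha})$. This is $O(N_k^{-1/200})$, because $\delta\leq N_k^{-1/100}$ and $r\geq N_k^{-A^6}$. Each level ranges over a compact subset of a finite dimensional space. Since the bounds are summable, the set $K$ of all possible sums is compact.
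\end{proof}

From now on we fix $f$ as in Theorem \ref{main} and write $h=f+u_\omega$. Every table obtained from $h$ by deleting levels or changing labels has radius of curvature between two fixed positive constants. Let $\nu$ be the restriction of $\mathbb{P}\times m$ to $\{(\omega,x)\mid x\in X_h\}$. This is a finite measure, invariant under $(\omega,x)\mapsto(\omega,T_hx)$.

We say that a line \emph{hits} an arc if the arc contains the normal angle of its collision. The next observation allows us to reveal labels one at a time along an orbit.

\begin{lma}\label{hit}
If a line meets two tables which differ only in the labels of one level, then it hits the same arc of that level in both tables.
\end{lma}

\begin{proof}
The first expression in (\ref{map}) is strictly decreasing in $\theta$. When $\varphi+\theta$ is an endpoint of an arc, its value does not depend on the labels of that level.
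\end{proof}

We use the following conventions. Positive constants $c$ and $C$ may depend on $f$ and $A$, but not on $k$. An exponent written $O(1)$ is bounded by an absolute constant \emph{which does not depend on $A$}. We assume that $k$ is large, depending on $f$. Thus, for example, $\tau D^{O(1)}$ and $r_{j+1}^{1/4}r_j^{-O(1)}$ are as small as we please.

Let $h_0$ be $f$ plus all stages before stage $k$. Let $h_1$ be $h_0$ plus level 1 of stage $k$, and let $h_2$ be $h_1$ plus level 2. By (\ref{levelbounds}),
\begin{gather*}
\|h_0\|_{C^3}\leq N,\qquad \|h_1\|_{C^3}\leq r_1^{-1},\qquad \|h_2\|_{C^3}\leq r_2^{-1},\\
\|h_1-h_0\|_{C^1}\leq r_1,\qquad \|h_2-h_1\|_{C^1}\leq r_2,\qquad \|h-h_2\|_{C^1}\leq r_3 .
\end{gather*}
Level 4 and all later stages together have $C^1$ norm at most $r_4$.

\subsection{Tame sequences}

Call a line \emph{transversal} if it meets the table $h_0$ with $\sin\theta\geq N^{-5}$. Let $g$ and $\tilde g$ be any of the tables above. The lines in $X_g$ which are not transversal have measure at most $CN^{-10}$. Within distance $N^{-20}$ of a transversal line, (\ref{map}) gives $\|DT_g\|\leq N^{O(1)}$ and
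\begin{equation}\label{closetables}
|T_{\tilde g}x-T_gx|+|\psi_{\tilde g}(x)-\psi_g(x)|\leq N^{O(1)}\|\tilde g-g\|_{C^1}.
\end{equation}
If $B\geq N$ and $\|g\|_{C^3}\leq B$, then on the same set the second derivatives of $T_g$ and $\psi_g$, and the first derivative of $w_g$, are at most $B^{O(1)}$.

Let $x_0,\dots,x_n$ be transversal lines, with $n\leq N$. They need not form an orbit. Their \emph{transfer matrices} for the table $g$ are
\[
\Pi_{s,t}=DT_g(x_{t-1})\cdots DT_g(x_s),\qquad 0\leq s\leq t\leq n .
\]
The sequence is \emph{$B$-tame} if all of these have norm at most $B$. We record two elementary facts.
\begin{itemize}
\item[(T1)] If each factor in a $B$-tame product is changed by at most $\eta\leq1/(2NB)$, then each $\Pi_{s,t}$ changes by at most $2NB^2\eta$. This follows by writing the difference as a telescoping sum.
\item[(T2)] If the sources at $0$ and $1$ along an orbit are bounded by $B\geq1$ at times $0,\dots,n$, then the orbit is $N^{O(1)}B^2$-tame. Indeed, these two solutions have Wronskian $\pm\ell_0$, and every chord has length at least $cN^{-5}$. The same holds if the $\kappa_t$ are changed by bounded factors.
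\end{itemize}

\begin{lma}\label{shadow}
There is an absolute constant $C_0$ for which the following holds. Let $B\geq N$, $\|g\|_{C^3}\leq B$ and $\eta\leq B^{-2C_0}$. Suppose that $x_0,\dots,x_n$ is $B$-tame for $g$, that $|x_0'-x_0|\leq\eta$, and that
\[
|x_{t+1}-T_gx_t|\leq\eta,\qquad |x'_{t+1}-T_gx'_t|\leq\eta\qquad(0\leq t<n).
\]
Then $|x_t'-x_t|\leq B^{C_0}\eta$ for all $t$, and the transfer matrices of the two sequences differ by at most $B^{C_0}\eta$. Moreover, the second derivative of $T_g^n$ is at most $B^{C_0}$ within distance $B^{-2C_0}$ of $x_0$.
\end{lma}

\begin{proof}
The differences $\Delta_t=x_t'-x_t$ satisfy
\[
|\Delta_{t+1}-DT_g(x_t)\Delta_t|\leq2\eta+B^{O(1)}|\Delta_t|^2 .
\]
If $C_0$ is large, summing this and using induction on $t$ gives $|\Delta_t|\leq4NB\eta$. The second claim now follows from (T1). For the last, apply this with $\eta=B^{-2C_0}$ to the orbits of points near $x_0$. The chain rule expresses $D^2T_g^n$ as a sum of $n$ terms, each involving one second derivative of $T_g$ and three transfer matrices.
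\end{proof}

By (\ref{closetables}), the lemma applies in particular to the orbits of any table which is sufficiently $C^1$ close to $g$.

\subsection{Two probabilistic estimates}

The first estimate explains our choice of labels at level 2. Call a polynomial \emph{multi-affine} if it has degree at most one in each variable.

\begin{lma}\label{stable}
Let $\xi,\xi_1,\dots,\xi_n$ be independent symmetric $\frac12$-stable variables. For all real $a,b$ and every real multi-affine polynomial $P$,
\[
\E|a+b\xi|^{-1/2}\leq C\max(|a|,|b|)^{-1/2},\qquad
\E|P(\xi_1,\dots,\xi_n)|^{-1/2}\leq|P(0)|^{-1/2}.
\]
\end{lma}

\begin{proof}
Let $q_t(x)=t^{-2}q_1(x/t^2)$ be the densities of the stable semigroup. Recall that $q_1(x)\leq C(1+|x|)^{-3/2}$. By scaling, $\int_0^\infty q_t(x)\,dt=c|x|^{-1/2}$. Convolving with $q_1$ gives
\[
\E|x+\xi|^{-1/2}=\frac1c\int_1^\infty q_t(x)\,dt\leq\min\big(|x|^{-1/2},C\big).
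\]
This proves the first inequality. It also shows that $\E|a+b\xi|^{-1/2}\leq|a|^{-1/2}$, and applying this to each variable in turn proves the second.
\end{proof}

For small $\delta$, call a random variable \emph{$\delta$-regular} if it takes values in an interval $J\subset[0,C/\delta]$ with $c\delta^5\leq|J|\leq C\delta^4$, and has density between $c/|J|$ and $C/|J|$ on $J$. Let $\mathcal{U}$ be the unitary representation of $SL(2,\R)$ on $L^2$ of the projective line, with normalised arc length, given by
\[
(\mathcal{U}(Q)\zeta)(e)=|Q^{-1}e|^{-1}\zeta(Q^{-1}e),\qquad |e|=1 .
\]
Note that
\begin{equation}\label{coefficient}
\langle\mathcal{U}(Q)1,1\rangle\geq\|Q\|^{-1}.
\end{equation}

\begin{lma}\label{matrices}
Let $\kappa,\kappa'$ be independent and $\delta$-regular, let $c\delta\leq\ell\leq C$, and put $W=L(\kappa')F(\ell)L(\kappa)$. Then:
\begin{itemize}
\item[(1)] $\E\log\|Q'WQ\|\geq\log\|Q'\|+\log\|Q\|-C\log(1/\delta)$ for all $Q,Q'\in SL(2,\R)$;
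\item[(2)] $\|\E\,\mathcal{U}(W)\|\leq1-c\delta^{12}$.
\end{itemize}
\end{lma}

\begin{proof}
(1) By the singular value decomposition there are unit vectors $e,e'$, depending only on $Q$ and $Q'$, with $\|Q'WQ\|\geq\|Q'\|\,\|Q\|\,|\langle e',We\rangle|$. The matrix $W$ is multi-affine in $(\kappa,\kappa')$, with coefficients
\[
\begin{pmatrix}1&\ell\\0&1\end{pmatrix},\quad
-\begin{pmatrix}\ell&0\\1&0\end{pmatrix},\quad
-\begin{pmatrix}0&0\\1&\ell\end{pmatrix},\quad
\begin{pmatrix}0&0\\ \ell&0\end{pmatrix}.
\]
Every matrix of norm 1 is a combination of these four with weights at most $C\delta^{-3}$. So some coefficient of $\langle e',We\rangle$ has modulus at least $c\delta^3$. For $\delta$-regular $\kappa$ we have
\[
\E\log|a+b\kappa|\geq\log\max(|a|,|b|)-C\log(1/\delta).
\]
Indeed, either $|a+b\kappa|\geq|a|/2$ throughout, or $|b|\geq c\delta|a|$ and we use the bound on the density. Applying this twice proves (1).

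(2) The matrices $L(1)$ and $F(-1)L(1)F(1)$ are unipotent with different fixed directions, so they preserve no common probability measure on the projective line. By weak compactness, applied to the measures with density $|\zeta|^2$, there is $c_0>0$ such that one of them moves any $\zeta\in L^2$ by at least $c_0\|\zeta\|$. After conjugating by a diagonal matrix, the same holds for
\begin{equation}\label{pair}
L(1/\ell)\quad\text{and}\quad F(-\ell)L(1/\ell)F(\ell).
\end{equation}

Put $P=\E\,\mathcal{U}(L(\kappa))$ and $d(s)=\|\mathcal{U}(L(s))\zeta-\zeta\|$. If $\tilde\kappa$ is an independent copy of $\kappa$, then
\[
\|\zeta\|^2-\|P\zeta\|^2=\tfrac12\,\E\,d(\kappa-\tilde\kappa)^2 .
\]
Suppose that this is at most $\eta$. The density of $\kappa-\tilde\kappa$ is at least $c/|J|$ on $[-|J|/2,|J|/2]$, and $d$ is subadditive. Hence $d(s)\leq C\sqrt\eta$ for $|s|\leq|J|/4$, and so $d(1/\ell)\leq C\delta^{-6}\sqrt\eta$. The same applies to $P'=\E\,\mathcal{U}(L(\kappa'))$.

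Now let $\|\zeta\|=1$ and $\|P'\,\mathcal{U}(F(\ell))P\zeta\|^2=1-\eta$. Apply the last estimate to $P$ and $\zeta$, and then to $P'$ and $\mathcal{U}(F(\ell))P\zeta$. Since $P$ is a contraction commuting with $\mathcal{U}(L(1/\ell))$, both matrices in (\ref{pair}) move $P\zeta$ by at most $C\delta^{-6}\sqrt\eta$. As $\|P\zeta\|^2\geq1-\eta$, it follows that $\eta\geq c\delta^{12}$.
\end{proof}

\section{Proofs}

Theorem \ref{main} will follow from Lemmas \ref{growth} and \ref{doubling}, which use the labels of level 4. Both depend on Lemma \ref{key}, which says that $N$ successive collisions are very likely to lie in different arcs. The first three levels serve only to prove this.

\subsection{Separation of collisions}\label{separation}

Put $R=r_2^{1/2}$. Level 1 separates the collisions of an orbit for as long as the orbit is tame. When tameness fails, level 2 makes a point source spread out. Level 3 then uses this spreading to prevent a return.

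\begin{lma}\label{tame}
Let $Y$ be the set of lines $x$ such that, for some $1\leq j\leq N$, the $h_1$-orbit $x_0,\dots,x_j$ of $x$ is transversal and $D^2$-tame, and $|\psi_j-\psi_0|\leq R$. Then $\E\,m(Y)\leq CN^{-4}$.
\end{lma}

\begin{proof}
Fix $h_0$. By invariance of $m$, the lines for which one of the first $N+1$ collisions lies outside the cores of level 1 have measure at most $CN^{-4}$. We discard them.

Fix $x$ and $j$. Call $\beta$ \emph{admissible} if the $h_1$-orbit $x_0,\dots,x_j$ is transversal and $D^2$-tame, and has all its collisions in cores. We claim that
\begin{equation}\label{wegner}
\mathbb{P}\big(\beta\text{ is admissible and }|G(0,j)|<\tau^3\big)\leq CN\tau .
\end{equation}
If $j=1$ then $G(0,1)=\ell_0\geq\tau^3$, so let $j\geq2$.

Along an admissible orbit, $DT_{h_1}$ and $DT_{h_0}$ differ by at most $N^{O(1)}\tau$. By (T1), the orbit is a $2D^2$-tame sequence for $h_0$. By Lemma \ref{shadow}, it lies within $D^{O(1)}r_1$ of the $h_0$-orbit of $x$, which does not depend on $\beta$. On the cores we have $\rho_{h_1}=\rho_{h_0}+\beta+O(r_1^2)$.

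Let $J(\beta)$ be the symmetric matrix of the left-hand side of (\ref{jacobi}) on $1\leq t<j$, with zero boundary values, formed from the $h_0$-orbit but with $\rho_t$ replaced by $\rho_t+\beta$. For admissible $\beta$, it differs by at most $D^{O(1)}r_1$ from the matrix $\tilde J$ formed from the $h_1$-orbit. Now $J'(\beta)$ is diagonal with entries at least $c$, so every eigenvalue of $J(\beta)$ increases at rate at least $c$. Outside a set of $\beta$ of length $CN\tau^2$, no eigenvalue lies in $[-\tau^2,\tau^2]$, and then $\|\tilde J^{-1}\|\leq2\tau^{-2}$. The vector $y=(G(0,t))_{1\leq t<j}$ has first entry $\ell_0$, and the only non-zero entry of $\tilde Jy$ is $G(0,j)/\ell_{j-1}$. Hence $|G(0,j)|\geq\ell_0\ell_{j-1}\tau^2/2\geq\tau^3$, which proves (\ref{wegner}).

Now fix $\beta$ and $j$. Consider a line whose orbit is transversal and $D^2$-tame, with $|G(0,j)|\geq\tau^3$. Rotating this line about its point of collision leaves $\psi_0$ unchanged. So, by (\ref{dpsi}), the function $\Psi=\psi_j-\psi_0$ has gradient at least $c\tau^3$ there. By Lemma \ref{shadow} with $B=r_1^{-1}$, its second derivatives are at most $r_1^{-O(1)}$ on a neighbourhood of radius $r_1^{O(1)}$.

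Divide the space of lines into squares of side $r_1^{C_1}$, where $C_1$ is a large absolute constant. On a square containing such a line, one partial derivative of $\Psi$ has constant sign and modulus at least $c\tau^3$. The set where $|\Psi|\leq R$ therefore occupies a proportion at most $CR\tau^{-3}r_1^{-C_1}\leq D^{-1}$ of the square. Summing this bound and (\ref{wegner}) over $j$ completes the proof.
\end{proof}

Call $x\in X_{h_2}$ \emph{good} if there is $1\leq n\leq N$ such that its $h_2$-orbit $x_0,\dots,x_n$ has the following properties:
\begin{itemize}
\item[(1)] it is transversal and $D$-tame;
\item[(2)] $|\psi_t-\psi_0|\geq R/2$ for $1\leq t\leq n$;
\item[(3)] either $n=N$ or $|G(0,n)|\geq N^{30}$.
\end{itemize}

\begin{lma}\label{good}
The expected measure of the set of lines in $X_{h_2}$ which are not good is at most $CN^{-3}$.
\end{lma}

\begin{proof}
We may assume that the first $N+1$ lines of the $h_1$-orbit of $x$ are transversal and lie outside $Y$. We may also assume that the first $N+1$ lines of its $h_2$-orbit are transversal and hit cores of level 2. By invariance and Lemma \ref{tame}, the exceptions have expected measure at most $CN^{-3}$.

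Fix $h_1$ and $x$. Let $e$ be the first time at which the $h_1$-orbit $x_0,\dots,x_e$ is not $D$-tame, with $e=N$ if there is no such time up to $N$. This segment is $D^2$-tame, so $\psi_0,\dots,\psi_e$ are more than $R$ apart. Whatever the labels of level 2, Lemma \ref{shadow} shows that the $h_2$-orbit and its collisions stay within $r_1^{-O(1)}r_2<R/4$ of this segment and its collisions. This gives (2) up to time $e$. It also shows that the $h_2$-orbit hits distinct arcs of level 2 up to time $e$.

By Lemma \ref{hit}, each of these arcs is determined by the labels of the earlier ones. Their stable variables $\xi_0,\dots,\xi_e$ are therefore independent. Outside an event of probability $CN^{-4}$, all of them satisfy $|\xi_t|\leq N^{10}$.

Let $\ell_t,\rho_t,\kappa_t$ refer to the $h_1$-orbit, and put $\varepsilon_t=N^{-30}\xi_t/\rho_t$. The \emph{model equation} is (\ref{jacobi}) with $\kappa_t$ replaced by $\kappa_t/(1+\varepsilon_t)$. When all $|\xi_t|\leq N^{10}$, its coefficients differ from those of the $h_2$-orbit by at most $r_1^{-O(1)}r_2$, and every product of distinct factors $1+\varepsilon_t$ lies in $[\frac12,2]$. Let $y,z$ be the sources at $0,1$ for the $h_1$-orbit, and let $\hat y,\hat z$ be the sources at $0,1$ for the model equation.

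Fix $2\leq t\leq e$. Put $V=\prod_{1<s<t}(1+\varepsilon_s)$, and let $\hat y^0_t$ be the value of $\hat y_t$ when $\xi_1$ is replaced by 0. The identity
\[
(1+\varepsilon)L\big(\kappa/(1+\varepsilon)\big)=L(\kappa)+\varepsilon\,\mathrm{Id}
\]
shows that $V\hat y_t^0$ and $V\hat z_t$ are multi-affine in $\xi_2,\dots,\xi_{t-1}$. Their values at the origin are $y_t$ and $z_t$. Comparing slopes just after collision 1 gives
\[
(1+\varepsilon_1)V\hat y_t=V\hat y^0_t+\varepsilon_1\big(V\hat y^0_t+\kappa_1\ell_0V\hat z_t\big).
\]
Integrating first over $\xi_1$, and then over the remaining variables, Lemma \ref{stable} yields
\begin{align*}
\E\Big(|(1+\varepsilon_1)V\hat y_t|^{-1/2}\ \Big|\ \xi_2,\dots,\xi_{t-1}\Big)&\leq N^{O(1)}\max\big(|V\hat y^0_t|,|V\hat z_t|\big)^{-1/2},\\
\E\,|(1+\varepsilon_1)V\hat y_t|^{-1/2}&\leq N^{O(1)}\max\big(|y_t|,|z_t|\big)^{-1/2}.
\end{align*}
By Markov's inequality and a union bound, outside an event of probability $CN^{-4}$ we have
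\begin{equation}\label{spread}
|\hat y_t|\geq N^{-O(1)}\max\big(|\hat z_t|,|y_t|,|z_t|\big)\qquad(2\leq t\leq e).
\end{equation}

If the $h_1$-segment is not $D$-tame, then (T2) gives $\max(|y_t|,|z_t|)\geq D^{1/3}$ for some $t\leq e$. In that case $|\hat y_t|\geq2N^{30}$ by (\ref{spread}). Let $n\leq e$ be the first time at which $|\hat y_n|\geq2N^{30}$. If there is none, then $e=N$ and we put $n=N$. Up to time $n$ we have $|\hat y_t|\leq N^{O(1)}$, and so $|\hat z_t|\leq N^{O(1)}$ by (\ref{spread}). By (T2), the model equation is $N^{O(1)}$-tame up to time $n$. By (T1), the $h_2$-orbit is $D$-tame up to time $n$, and its source at 0 differs from $\hat y$ by less than 1. Thus $x$ is good.
\end{proof}

\begin{lma}\label{key}
Outside a set of $\nu$-measure at most $CN^{-2}$, the lines $x,T_hx,\dots,T_h^Nx$ hit the cores of distinct arcs of level 3. In particular, they hit distinct arcs of level 4.
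\end{lma}

\begin{proof}
In this proof $x_t$ denotes the $h$-orbit, while $T$, $\psi(\cdot)$, $w$ and $\Pi_{s,t}$ refer to the table $h_2$. For $1\leq i<j\leq N$, let $E_{i,j}$ be the event that:
\begin{itemize}
\item[(a)] $x_0,\dots,x_j$ are transversal, $x_0,\dots,x_{j-1}$ hit the cores of distinct arcs of level 3, and $x_j$ hits the same arc as $x_0$;
\item[(b)] the sequence $x_i,\dots,x_j$ is $D^2$-tame for $h_2$, and
\[
\big|d\psi(x_j)\,\Pi_{i+1,j}\,w(x_i)\big|\geq N^{29}.
\]
\end{itemize}

We first show that a return forces one of these events. By invariance and Lemma \ref{good}, we may discard a set of measure $CN^{-2}$ and assume that, for $0\leq t\leq N+1$, the line $x_t$ is transversal and hits a core of level 3, and $\bar x_t$ is good. If an arc is hit twice, take a shortest segment on which this happens, and shift time so that it is $x_0,\dots,x_j$. Then (a) holds.

Let $n$ be the time provided by the goodness of $\bar x_{j+1}$. By Lemma \ref{shadow} with $B=r_2^{-1}$, the $h$-orbit $\bar x_{j+1},\bar x_j,\dots$ stays within $r_3^{1/2}$ of the $h_2$-orbit of $\bar x_{j+1}$ for $\min(n,j)$ steps. Collisions $j$ and $0$ are at most $2\pi r_3$ apart, so property (2) forces $n<j$. Put $i=j-n$ and reverse time again. We find that $x_i,\dots,x_j$ lies within $N^{O(1)}r_3^{1/2}$ of an $N^{O(1)}D$-tame orbit of $h_2$ on which $|G(i,j)|\geq N^{30}$. By (\ref{dpsi}) and (\ref{tilt}), the quantity in (b), evaluated on that orbit, is
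\[
\frac{2|G(i,j)|}{\rho_i\rho_j\sin\theta_j}\geq cN^{30}.
\]
By (T1), passing back to $x_i,\dots,x_j$ changes this quantity and the transfer matrices by at most $r_2^{-O(1)}r_3^{1/2}$. So (b) holds.

There are at most $N^3$ choices of the shift and of $i$ and $j$. It therefore suffices to prove that
\begin{equation}\label{return}
\nu(E_{i,j})\leq CN^{-9}.
\end{equation}

Fix a transversal $x_0$ and all labels except those of level 3. Given $b_0,\dots,b_{j-1}$, generate a sequence of lines by using the label $b_t$ on whichever arc $x_t$ hits. By Lemma \ref{hit}, labels revealed along the true orbit are independent until an arc is repeated. Hence the probability of $E_{i,j}$ equals the probability that the generated sequence satisfies (a) and (b), when the $b_t$ are independent and uniform in $[-N^{-20}r_3,N^{-20}r_3]$.

At a collision in a core with label $b_t$, we have $h=h_2+O(r_3^2)$ and $h'=h_2'+b_t+O(r_4)$. Taylor expansion of (\ref{map}) shows that a sequence satisfying (a) obeys
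\begin{equation}\label{chain}
x_{t+1}=Tx_t+b_tw(x_t)+O(r_3^{3/2}),\qquad 0\leq t<j .
\end{equation}
Fix every $b_t$ with $t\neq i$. Suppose that two values $b_i,b_i'$ produce sequences $(x_t),(x_t')$ which both satisfy (a) and (b). They agree up to time $i$, and $|x_t'-x_t|\leq r_2^{-O(1)}r_3$ afterwards by Lemma \ref{shadow}. Subtracting the two instances of (\ref{chain}) gives
\begin{align*}
x'_{i+1}-x_{i+1}&=(b_i'-b_i)w(x_i)+O(r_3^{3/2}),\\
x'_{t+1}-x_{t+1}&=DT(x_t)(x_t'-x_t)+O(r_3^{3/2})\qquad(i<t<j).
\end{align*}
Using tameness to sum the errors, we obtain
\[
\psi(x_j')-\psi(x_j)=(b_i'-b_i)\,d\psi(x_j)\,\Pi_{i+1,j}\,w(x_i)+O(r_3).
\]
Both $x_j$ and $x_j'$ hit the arc hit by $x_0$, so the left-hand side is $O(r_3)$. By (b), $|b_i'-b_i|\leq CN^{-29}r_3$. The possible values of $b_i$ thus have probability at most $CN^{-9}$, and (\ref{return}) follows.

Finally, distinct cores of level 3 are more than $N^{-5}r_3$ apart, which exceeds the length of an arc of level 4.
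\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{mainproof}

In this section $\delta=N^{-1/100}$, the function $v$ is level 4 of stage $k$, and all orbits are $h$-orbits. We first show that most of the curvatures along an orbit remain random after the orbit has been specified.

Call a collision \emph{free} if the following hold:
\begin{itemize}
\item[(1)] it lies in a core of level 4, and $\sin\theta\geq\delta$;
\item[(2)] every triple $(a_0,a_1,a_2)$ with $|a_2|\leq\delta^5$ which gives the same values of $v(\psi)$ and $v'(\psi)$ belongs to the box of labels.
\end{itemize}
Varying $a_2$ with these two values fixed changes $a_1$ by $O(\delta^5r_4)$ and $a_0$ by $O(\delta^5r_4^2)$. So (2) holds unless the label lies in a part of the box of relative volume $O(\delta)$. By Lemma \ref{hit} and invariance,
\begin{equation}\label{free}
\nu(\text{collision $t$ is not free})\leq C\delta\qquad\text{for every }t .
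\end{equation}

Let $\mathcal{D}$ be the event that $x_0$ is transversal and $x_0,\dots,x_N$ hit distinct arcs of level 4. Its complement has measure at most $CN^{-2}$, by Lemma \ref{key}.

\begin{lma}\label{conditional}
There is a $\sigma$-algebra $\mathcal{G}$ containing $\mathcal{D}$ with the following properties on $\mathcal{D}$, for times $0\leq t<N$. The set of free times, the lengths $\ell_t$, and the values of $\kappa_t$ at times which are not free are $\mathcal{G}$-measurable. Given $\mathcal{G}$, the values of $\kappa_t$ at free times are independent and $\delta$-regular.
\end{lma}

\begin{proof}
Consider first a single collision. Fix the incoming line and the function $h-v$, and suppose that the collision lies in the core of an arc $I$. Put $s=\psi-\psi_I$ and $v_0=v(\psi)$. The first equation in (\ref{map}) determines $v'(\psi)$ as a $C^1$ function $V(\psi,v_0)$. So $(\psi,v_0)$ determines the point of collision, the outgoing line, and whether the collision is free. The label is recovered from $(\psi,v_0,a_2)$ by
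\[
a_1=V-a_2s,\qquad a_0=v_0-Vs+\tfrac12a_2s^2 .
\]
Differentiating (\ref{map}) gives $\partial_{v_0}V=\cot\theta$ and $\partial_\psi V=a_2-\rho_h(\psi)-V\cot\theta$. Hence
\[
\det\frac{\partial(a_0,a_1)}{\partial(\psi,v_0)}=a_2-\partial_\psi V-V\,\partial_{v_0}V=\rho_h(\psi).
\]
Now $\rho_h(\psi)-a_2$ is determined by $(\psi,v_0)$. At a free collision, the conditional law of $a_2$ given $(\psi,v_0)$ therefore has density proportional to $\rho_h(\psi)$ on the whole of $[-\delta^5,\delta^5]$. Since $\sin\theta\geq\delta$, the variable $\kappa=2/(\rho_h\sin\theta)$ is conditionally $\delta$-regular.

Let $\mathcal{G}$ record $x_0$ and the labels of all other levels, together with the following data for $t=0,\dots,N$, stopping if an arc is about to be repeated: the pair $(\psi_t,v(\psi_t))$ if collision $t$ is free, and the whole label otherwise. By Lemma \ref{hit}, the data recorded before time $t$ determine the arc hit at time $t$. If this arc is new, then its label is independent of the labels already used. An unrecorded coefficient $a_2$ has no effect on the later data. The lemma follows by induction on $t$.
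\end{proof}

Write $M^{(n)}(x)=M(x_{n-1})\cdots M(x_0)$. Since $\|M\|\leq C/\sin\theta$, we have $\log\|M\|\in L^2(\nu)$. Also $\frac1n\log\|M^{(n)}\|\to\lambda_h$ almost everywhere and in $L^1(\nu)$, by Kingman's theorem.

\begin{lma}\label{growth}
Outside a set of $\nu$-measure at most $C\delta$, we have
\[
\log\|M^{(N)}\|\geq c\delta^{12}N .
\]
\end{lma}

\begin{proof}
Group the times $0,\dots,N-1$ into consecutive pairs. By (\ref{free}) and Markov's inequality, outside a set of measure $C\delta$ the event $\mathcal{D}$ holds and at least $N/4$ of the pairs consist of two free times. Condition on $\mathcal{G}$. By Lemma \ref{conditional}, the conditional expectation of $\mathcal{U}(M^{(N)})$ is a product of contractions. Each free pair contributes a factor of norm at most $1-c\delta^{12}$, by Lemma \ref{matrices}(2). So (\ref{coefficient}) gives
\[
\E\big(\|M^{(N)}\|^{-1}\ \big|\ \mathcal{G}\big)\leq\exp(-c\delta^{12}N).
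\]
As $\delta^{12}N=N^{22/25}$, another use of Markov's inequality proves the lemma.
\end{proof}

It remains to show that this growth is not cancelled at later times. Put
\[
\Lambda(n)=\frac1n\int\log\|M^{(n)}\|\,d\nu .
\]

\begin{lma}\label{doubling}
For all large $k$,
\[
\Lambda(N_k)-\int\lambda_h\,d\nu\leq\frac{C\log N_k}{N_k}.
\]
\end{lma}

\begin{proof}
Work at a stage with $N\geq2n$, and consider
\[
\Theta=\log\|M^{(n)}(x_n)\|+\log\|M^{(n)}(x_0)\|-\log\|M^{(2n)}(x_0)\| .
\]
Then $0\leq\Theta\leq\sum_{t<2n}\log\|M(x_t)\|$, so $\|\Theta\|_{L^2(\nu)}\leq Cn$. By invariance, $\int\Theta\,d\nu=2n(\Lambda(n)-\Lambda(2n))$.

Suppose that $\mathcal{D}$ holds and that collisions $n-1$ and $n$ are free. Condition on $\mathcal{G}$ and on all other $\kappa_t$ with $t<2n$. We may write
\[
M^{(2n)}(x_0)=Q'L(\kappa_n)F(\ell_{n-1})L(\kappa_{n-1})Q,
\]
where $Q$ and $Q'$ are fixed, $\|M^{(n)}(x_0)\|\leq C\delta^{-1}\|Q\|$ and $\|M^{(n)}(x_n)\|\leq C\delta^{-1}\|Q'\|$. By Lemma \ref{matrices}(1), the conditional expectation of $\Theta$ is at most $C\log N$. The remaining set has measure at most $C\delta$, and contributes at most $Cn\delta^{1/2}$ by the Cauchy--Schwarz inequality. Hence
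\[
\Lambda(n)-\Lambda(2n)\leq\frac{C\log N}{n}+CN^{-1/200}.
\]
Take $N=N_{k+1}$ and sum over the powers of two $n$ with $N_k\leq n<N_{k+1}$. This gives
\[
\Lambda(N_k)-\Lambda(N_{k+1})\leq C\log N_{k+1}\big(N_k^{-1}+N_{k+1}^{-1/200}\big)\leq\frac{C\log N_k}{N_k}.
\]
Summing over all later stages proves the lemma.
\end{proof}

We can now finish the proof. The set $Z=\{(\omega,x)\mid\lambda_h(x)=0\}$ is invariant. By subadditivity, the integral of $\frac1N\log\|M^{(N)}\|$ over the complement of $Z$ is at least $\int\lambda_h\,d\nu$. So, with $N=N_k$, Lemma \ref{doubling} gives
\[
\int_Z\log\|M^{(N)}\|\,d\nu\leq C\log N .
\]
The integrand is non-negative, and Lemma \ref{growth} implies that
\[
\nu(Z)\leq C\delta+\frac{C\log N}{\delta^{12}N}=CN^{-1/100}+CN^{-22/25}\log N .
\]
Letting $k\to\infty$ shows that $\nu(Z)=0$. By Fubini's Theorem, $f+u_\omega$ is hyperbolic for almost all $\omega$. Together with Lemma \ref{compact}, this proves Theorem \ref{main}. \hfill\qed

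\subsection{Proofs of Corollaries \ref{entropy} and \ref{closing}}\label{corproofs}

We use two standard theorems about a $C^{1+\alpha}$ diffeomorphism of a closed surface and an invariant probability measure.
\begin{itemize}
\item[(1)] If the measure is absolutely continuous, then its entropy is the integral of the sum of the positive Lyapunov exponents. This is Pesin's formula, in the form proved by Ma\~n\'e \cite{mane}.
\item[(2)] If almost every point has one positive and one negative exponent, then the support of the measure lies in the closure of the hyperbolic periodic points. This is due to Katok \cite{katok}.
\end{itemize}
To apply them we must check the behaviour of the billiard map at grazing collisions.

\begin{lma}\label{extension}
If $h$ is a $C^{2+\alpha}$ table then, in the coordinates $(\psi,\theta)$, the map $T_h$ extends to a $C^{1+\alpha}$ diffeomorphism of the torus $\T\times(\R/\pi\mathbb{Z})$.
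\end{lma}

\begin{proof}
For $0<\theta<\pi$ the map is $C^{1+\alpha}$ by (\ref{map}) and the implicit function theorem. For small $\theta\geq0$ put
\[
Q_\pm(\varphi,\theta)=\Big(\int_0^\theta\rho_h(\varphi\pm t)\sin t\,dt\Big)^{1/2}.
\]
The image $(\psi_1,\theta_1)$ of $(\psi,\theta)$ is determined by
\[
\varphi=\psi+\theta=\psi_1-\theta_1,\qquad Q_-(\varphi,\theta)=Q_+(\varphi,\theta_1).
\]
Substituting $t=\theta t'$ shows that $Q_\pm/\theta$ is positive and $C^\alpha$ up to $\theta=0$. Moreover,
\begin{align*}
\partial_\theta(Q_\pm^2)&=\rho_h(\varphi\pm\theta)\sin\theta,\\
\partial_\varphi(Q_\pm^2)&=\pm\theta\int_0^1\big(\rho_h(\varphi\pm\theta)-\rho_h(\varphi\pm\theta t)\big)\cos(\theta t)\,dt .
\end{align*}
Thus $Q_\pm$ is $C^{1+\alpha}$ up to $\theta=0$, where $\partial_\varphi Q_\pm=0$ and $\partial_\theta Q_\pm=(\rho_h/2)^{1/2}$. It follows that $T_h$ is $C^{1+\alpha}$ up to the circle $\theta=0$, and fixes it pointwise with derivative $F(2)$. The involution $(\psi,\theta)\mapsto(\psi,\pi-\theta)$ conjugates $T_h$ to its inverse, so the same holds at $\theta=\pi$. The two circles can therefore be glued.
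\end{proof}

The change of coordinates between $(\varphi,p)$ and $(\psi,\theta)$, and its inverse, have derivatives bounded by $C/\sin\theta$. The logarithm of this bound is integrable, so the Lyapunov exponents agree almost everywhere in the two systems. If $h$ is hyperbolic, they are $\pm\lambda_h\neq0$. Corollary \ref{entropy} now follows from Theorem \ref{main}, Lemma \ref{extension} and the two theorems above, on letting $\varepsilon_0\to0$.

For Corollary \ref{closing}, choose $\omega$ so that $f+u_\omega$ is hyperbolic. This table has a hyperbolic periodic point in $U$, and such a point persists under $C^2$ small changes of the table. The partial sums of the series $u_\omega$ are smooth and converge in $C^{2+\alpha}$. Adding a sufficiently long partial sum to $f$ therefore gives the required table. In particular, the tables with a hyperbolic periodic point in $U$ form an open and dense set in the $C^2$ topology. Intersecting these sets over a countable basis of open sets $U$ completes the proof. \hfill\qed

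\end{document}
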